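\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}\newcommand{\LL}{\mathbb L}\newcommand{\KK}{\mathbb K}
\newcommand{\cO}{\mathcal O}\newcommand{\cC}{\mathcal C}\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}\newcommand{\cV}{\mathcal V}\newcommand{\cF}{\mathcal F}
\newcommand{\fM}{\mathfrak M}\newcommand{\sE}{\mathsf E}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\at}{at}
\DeclareMathOperator{\spe}{sp}\DeclareMathOperator{\im}{im}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem*{theom}{Theorem}
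\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{expl}[theo]{Example}

\begin{document}

\title{A Multiple Cover Formula for Torsion Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Enriques surfaces and four of the seven families of bielliptic surfaces have $p$-torsion in their second homology, with $p=2$ or $3$. We determine how their Gromov--Witten classes depend on this torsion, in every genus, every curve class and for all insertions. Up to an explicit power of $p$, twisting by a character of order $p$ which is non-trivial on the torsion amounts to the substitution $\mathsf q\mapsto\mathsf q^p$. We prove the same statement for the Enriques Calabi--Yau threefold in all curve classes, and deduce a torsion refinement of the Klemm--Mari\~no formula. The proof lets the torsion degenerate to an infinitesimal group scheme in characteristic $p$, where the difference between two torsion classes localizes on inseparable maps.
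\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting}

Let $S$ be a minimal complex projective surface of Kodaira dimension zero such that $H_2(S,\ZZ)$ has a non-zero torsion subgroup $T$. There are five deformation families \cite{Se,Bl}:
\begin{itemize}
\item Enriques surfaces, for which $T=\ZZ/2$ is generated by $K_S$;
\item bielliptic surfaces $(E_1\times E_2)/\Gamma$ with $\Gamma=\ZZ/2$, $(\ZZ/2)^2$, $\ZZ/4$ or $\ZZ/3$, for which $T=(\ZZ/2)^2$, $\ZZ/2$, $\ZZ/2$ or $\ZZ/3$ respectively.
\end{itemize}
Let $p$ be the prime which kills $T$. The group $H_2(S,\ZZ)$ is the N\'eron--Severi group, and its quotient by $T$ is $\Num(S)$. For $2g-2+n>0$, a class $\beta\in H_2(S,\ZZ)$ and a tuple $\gamma=(\gamma_1,\dots,\gamma_n)$ of homogeneous classes in $H^\bullet(S,\QQ)$, we consider the Gromov--Witten class
\[
\Omega_{g,\beta}(\gamma)=\mathrm{st}_*\Bigl(\prod_i\mathrm{ev}_i^*\gamma_i\cap[\overline M_{g,n}(S,\beta)]^\vir\Bigr)\in H^{2e}(\overline M_{g,n},\QQ).
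\]
Here $e=2g-2+\sum\deg\gamma_i$, and $\deg$ is half the real degree. For $b\in\Num(S)$, let $\overline\Omega_{g,b}$ be the sum of the $\Omega_{g,\beta}$ over the lifts $\beta$ of $b$. We set $\overline\Omega_{g,b/p}=0$ if $b$ is not divisible by $p$.

The main known evaluations concern these sums. Oberdieck proved the Klemm--Mari\~no formula for Enriques surfaces modulo torsion \cite{Ob}, and Blomme computed the invariants of bielliptic surfaces with point and $\lambda$-insertions modulo torsion \cite{Bl}. Recovering the torsion part in the bielliptic case is one of the problems for which Blomme and Carocci introduced correlated Gromov--Witten invariants \cite{BC1}. In this paper we determine the dependence on torsion for all five families.

\subsection{The multiple cover formula}

\begin{theom}[Theorem \ref{theo-surfaces}]
The class
\[
\Omega_{g,\beta}(\gamma)-p^{e}\sum_{p\beta'=\beta}\Omega_{g,\beta'}(\gamma)
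\]
only depends on the image $b$ of $\beta$ in $\Num(S)$. Equivalently,
\begin{equation}\label{eq-main}
\Omega_{g,\beta}(\gamma)=\frac1{|T|}\,\overline\Omega_{g,b}(\gamma)+\Bigl(\delta_\beta-\frac1{|T|}\Bigr)p^{e}\,\overline\Omega_{g,b/p}(\gamma),
\end{equation}
where $\delta_\beta=1$ if $\beta\in pH_2(S,\ZZ)$ and $\delta_\beta=0$ otherwise.
\end{theom}

In terms of generating series, for every character $\chi\colon H_2(S,\ZZ)\to\mu_p$ which is non-trivial on $T$,
\[
\sum_\beta\chi(\beta)\,\Omega_{g,\beta}(\gamma)\,\mathsf q^{b}=p^e\sum_b\overline\Omega_{g,b}(\gamma)\,\mathsf q^{pb}.
\]
The same substitution can be seen in the local correlated invariants of \cite{BC1}: a non-trivial character sends their refined divisor sum $\boldsymbol\sigma_p(a)$ to $\sigma(a/p)$.

The formula has the shape of the multiple cover formulas for reduced invariants of abelian and K3 surfaces, for which we refer to \cite{BC2,OP}. Here the virtual class is the ordinary one, and the classes being compared are numerically equivalent. They are in general not related by a deformation. On Enriques surfaces, Knutsen \cite{Kn} showed that two polarizations $H$ and $H+K_S$ are deformation equivalent exactly when $H$ is not divisible by $2$ in $\Num(S)$. See also the appendix on torsion in \cite{Ob}.

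\subsection{Applications}

\subsubsection{Explicit invariants}
For bielliptic surfaces, \eqref{eq-main} turns the formulas of \cite{Bl} into formulas for each integral class. With $m$ point insertions and a $\lambda$-class, the exponent is $e=2g-2+2m$. For Enriques surfaces we obtain a closed formula for the Hodge integrals in each integral class (Corollary \ref{coro-KM}).

\subsubsection{The Enriques Calabi--Yau threefold}
Curve counts in torsion classes on Calabi--Yau threefolds have been studied in the physics literature \cite{BKOS,KKSS}. Let $\widetilde S$ be the K3 cover of an Enriques surface $S$, let $E$ be an elliptic curve, and let $Q=(\widetilde S\times E)/(\ZZ/2)$, where the involution acts by $-1$ on $E$. Denote by $N_{g,\beta,d}$ the genus $g$ invariant of $Q$ counting curves of class $\beta\in H_2(S,\ZZ)$ over $S$ and of degree $d$ over $E/\pm1$.

\begin{theom}[Theorem \ref{theo-threefold}]
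For all $g$, $\beta$ and $d$,
\[
N_{g,2\beta,d}-N_{g,2\beta+K_S,d}=2^{2g-2}\bigl(N_{g,\beta,d}+N_{g,\beta+K_S,d}\bigr).
\]
If $\beta$ is not divisible by $2$ in $\Num(S)$, then $N_{g,\beta,d}=N_{g,\beta+K_S,d}$.
\end{theom}

Both theorems reduce the refined theory to the theory modulo torsion. They do not evaluate the latter.

\subsection{The correlator in characteristic $p$}

In \cite{BC1}, the moduli space of stable maps is split by a \emph{correlator} with values in a torsor under a finite group. Here the correlator is a character of the class of $\cO(f_*[C])$. We extend it over a discrete valuation ring of mixed characteristic, where it takes values in a group scheme $G$ of order $p$. We choose a model whose special fibre has trivial canonical bundle, and on which the $p$ points of $G$ collide.

The $2$-form on the special fibre gives a cosection in the sense of Kiem--Li \cite{KL}, which accounts for the equation of $G$. Where it is surjective, the virtual class is spread evenly over the points of $G$. It degenerates along the maps which factor through Frobenius. Theorem \ref{theo-frobenius} computes their contribution.

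The description of the cosection through the derived Picard stack follows Sch\"urg--To\"en--Vezzosi \cite{STV}. The localization uses two-periodic Koszul complexes \cite{PV} and Hochster's pairing \cite{Ho}, and is modelled on the theory of isotropic sections in \cite{OT,KP}. That theory inverts $2$, whereas $p=2$ is our main case. We therefore prove the isotropy directly, and compute the resulting sign by a variant of Mumford's parity argument \cite{Mu}.

\subsection{Future directions}

We expect a similar formula for Hilbert schemes of points on $S$, for which the parity computation of Section \ref{sec-parity} would have to be extended to higher rank. Since the proof uses specialization, it does not give \eqref{eq-main} in the Chow ring of $\overline M_{g,n}$ over $\CC$.

\section{Stable maps and models in mixed characteristic}

\subsection{Recollection on virtual classes}\label{sec-recollection}

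Chow groups have rational coefficients, complexes are graded cohomologically, and $\LL$ denotes the cotangent complex. Mapping stacks and fibre products are derived, in the sense of simplicial commutative rings. Let $\fM$ be the stack over $\ZZ$ of connected nodal curves of genus $g$ with $n$ markings. Let $\pi\colon\cC\to\fM$ be the universal curve and $\omega$ its dualizing sheaf.

\subsubsection{Stable maps}
Let $\cQ$ be smooth and projective over a Noetherian ring $R$. Fix the degrees of curves against finitely many line bundles, some combination of which is ample. The corresponding stack $M$ of stable maps is quasi-smooth over $\fM_R$. Its classical truncation is proper with finite diagonal \cite{AO}, although it need not be Deligne--Mumford.

Over a field, the rational Chow groups of this quotient stack are those of its coarse space \cite[Theorem 3]{EG}. Hence classes can be pushed forward to $\overline M_{g,n}\times\cQ^n$. Over a discrete valuation ring this commutes with the specialization map $\spe$, as one checks on a finite cover of $M$ by a scheme.

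\subsubsection{Charts}
A \emph{chart} is a smooth surjection $\widetilde M\to M$ from an affine derived scheme, with a closed immersion over $\fM_R$ into a scheme $\Spec A$ smooth over $\fM_R$. There are charts such that, on each fibre over $R$, the pullback is injective on the Chow group of the virtual dimension.

Indeed, $M$ is the quotient by some $\mathrm{GL}_r$ of a quasi-projective derived scheme. The latter maps equivariantly to an open subset, smooth over $\fM_R$, of a Hilbert scheme of pointed curves. We apply to both schemes the approximation defining equivariant Chow groups \cite{EG}, and then Jouanolou's trick. This gives a morphism of affine derived schemes $\widetilde M\to H$ with $H$ smooth over $\fM_R$, and we take $\Spec A=H\times\mathbb A^{r'}$.

We write $Z(s)$ for the derived zero locus of a section $s$ of a projective module $\sE$. Its ring of functions is the Koszul complex $(\bigwedge^\bullet\sE^\vee,\iota_s)$. If $A$ is complete along a quasi-smooth closed derived subscheme, the latter is of the form $Z(s)$: one lifts the conormal bundle to $A$ and applies Nakayama's lemma. A morphism $Z(\lambda)\to Z(s)$ over $A$, with $\lambda\in\Lambda$, is given by a linear map $\phi\colon\Lambda\to\sE$ such that $\phi(\lambda)=s$.

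\subsubsection{Inseparable maps}
Over $\fM_{\FF_p}$, let $F\colon\cC\to\cC'=\cC^{(p)}$ be the relative Frobenius. After any base change we have
\begin{equation}\label{eq-kernel}
\cO_{\cC'}=\ker(d\colon F_*\cO_\cC\to F_*\omega).
\end{equation}
At a node this follows from $d(x^i)=ix^i\,dx/x$ and $d(y^j)=-jy^j\,dx/x$. Thus a map $f$ from a nodal curve factors through $F$ if and only if $df$, seen as a section of $f^*T\otimes\omega$ with $T$ the tangent bundle of the target, vanishes. We call such maps \emph{inseparable}. They include the constant maps.

\subsection{Admissible families}

Let $R$ be a Noetherian flat $\ZZ_p$-algebra, and let $X\to\Spec R$ be a smooth projective family of Enriques or bielliptic surfaces. The derived Picard stack $\cP=\Map_R(X,B\mathbb G_m)$ has tangent complex $R\Gamma(X,\cO)[1]$. It is therefore quasi-smooth of virtual dimension $-\chi(\cO_X)$, which is also the dimension of its fibres. So $\cP$ is classical, and it is a flat local complete intersection over $R$. The same holds for the Picard scheme.

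\begin{defi}
An \emph{admissible family} consists of $X$ as above and of the following data:
\begin{enumerate}
\item an element $\theta\in R$ such that $a=\theta^{p-1}$ divides $p$, and such that the geometric fibres of $X$ over $R/\theta$ have trivial canonical bundle;
\item a Tate--Oort group scheme $G=\Spec R[t]/(P)$, where $P=t^p-at$ and the unit is $t=0$ \cite{TO};
\item a homomorphism $\chi\colon\Pic_{X/R}\to G$ whose restriction to $\Pic^\tau$ is faithfully flat.
\end{enumerate}
\end{defi}

The group $G$ is killed by $p$, and the roots of $P$ are $0$ and the $\zeta\theta$ with $\zeta^{p-1}=1$. A geometric fibre of $G$ is $\alpha_p$ exactly when both $a$ and $p/a$ vanish there. The morphism $\cP\to G$ is flat with complete intersection fibres, since group schemes locally of finite type over a field are local complete intersections.

\begin{prop}\label{prop-models}
Each of the five families contains the geometric generic fibre of some $X\to\Spec R$, where $R$ is a complete discrete valuation ring of mixed characteristic $(0,p)$ with algebraically closed residue field $k$, with the following properties. Line bundles on $X$ span the group $\Num$ of both fibres. Every non-zero homomorphism $T\to\ZZ/p$ is induced by an admissible $\chi$, for some identification $G(R)=\ZZ/p$. Moreover:
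\begin{enumerate}
\item In the bielliptic case $G_k\simeq\alpha_p$, and $T_{X_k}$ is trivial if $p=3$.
\item In the Enriques case $G=\Pic^\tau$ and $G_k\simeq\mu_2$. The family is pulled back from an admissible family over a complete local ring $R_0$, at whose closed point $G\simeq\alpha_2$.
\end{enumerate}
\end{prop}

We call these admissible families \emph{models}.

\begin{proof}
(1) Let $m$ be the exponent of $\Gamma$, and let $R$ be a large finite extension of $W(\overline\FF_p)$. Let $E_1$ be an elliptic curve over $R$ with ordinary reduction, and let $e_1\in E_1(R)$ have order $m$ on both fibres. Let $E_2$ have $j$-invariant $1728$ if $p=2$ and $0$ if $p=3$. It has supersingular reduction and an automorphism $\zeta$ of order $m$.

If $\Gamma$ is cyclic, set $\mathcal A=E_1\times E_2$. Otherwise let $\mathcal A$ be the quotient of $E_1\times E_2$ by the closure of $\langle(e',e'')\rangle$, where $e'$ generates $\mu_2\subset E_1$ and $e''$ has order $2$. The automorphism $(x,y)\mapsto(x+e_1,\zeta y)$ generates an action of $\ZZ/m$ on $\mathcal A$. It is free, because it is free on the quotient $E_1$, respectively $E_1/\mu_2$. Let $X=\mathcal A/(\ZZ/m)$. A $p$-group acts trivially on a line over $k$. Hence $X_k$ has trivial canonical bundle, and trivial tangent bundle when $\Gamma$ is cyclic.

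The lattice $\Num$ of the generic fibre is unimodular of rank $b_2$, so it equals that of $X_k$. We may thus choose a splitting $\Pic=\Pic^\tau\times\Num$. Given $T\to\ZZ/p$, let $G$ be the quotient of $\Pic^\tau$ by the closure of its kernel on the generic fibre \cite{An}. It is finite flat of order $p$ with constant generic fibre, so it has the required form. Let $\chi$ be the projection to $G$.

It remains to identify $G_k$. Let $E_2'\subset\mathcal A_k$ be the image of $E_{2,k}$. Then $X_k$ is fibred over $E_1'=(\mathcal A_k/E_2')/(\ZZ/m)$ with fibre $E_2'$. The kernel $\mu_m$ of $\Pic^\tau(X_k)\to\Pic^0(\mathcal A_k)$ is contained in $\Pic^0(E'_1)$. It follows that $\Pic^\tau(X_k)/\Pic^0(E_1')$ embeds in $\Pic^0(E_2')$. So $G_k$ is a subquotient of order $p$ of a supersingular elliptic curve, and $G_k\simeq\alpha_p$.

(2) For an Enriques surface in characteristic $2$, the group $\Pic^\tau$ is $\ZZ/2$, $\mu_2$ or $\alpha_2$, and the canonical bundle is trivial in the last two cases \cite{BM}. By Liedtke \cite{Li}, the $\alpha_2$-locus of the moduli stack lies in the closure of the $\mu_2$-locus, along which deformations are unobstructed. Hence there is a family over a complete local ring $R_0$, flat over $\ZZ_2$ with residue field $\overline\FF_2$, with an $\alpha_2$-fibre at the closed point and a $\mu_2$-fibre at some prime $\mathfrak p$.

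After a finite flat base change, a basis of the unimodular lattice $\Num$ of the closed fibre lifts to line bundles. This splits $\Pic$ as before, and we take $G=\Pic^\tau$. By flatness there is a discrete valuation ring of mixed characteristic over $R_0$ centred at $\mathfrak p$. We enlarge it to make it complete with algebraically closed residue field.
\end{proof}

In both cases $R$ can be taken to have the cardinality of the continuum, so that the algebraic closure of its fraction field $K$ is isomorphic to $\CC$.

\section{The correlator and its differential}

We need to differentiate the correlator on the derived level, compatibly with Frobenius. To do so, we pull it back from a smooth stack, on which the compatibilities follow from vanishing statements.

\subsection{The determinant line bundle}

Fix $N\geqslant2$. Let $\Bun\to\fM$ be the smooth stack of $\mathrm{SL}_N$-bundles, with universal bundle $\cV$, and set
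\[
\cL=\det R\pi_*\cV\otimes(\det R\pi_*\cO^N)^{-1}.
\]
Let $\Bun'\to\fM_{\FF_p}$ and $\cL'$ be the same objects for $\cC'$, and let $\varphi\colon\Bun'\to\Bun$ be the pullback along $F$.

We have $\LL_{\Bun/\fM}=R\pi_*(\mathfrak{sl}(\cV)^\vee\otimes\omega)$. The Atiyah class of $\cV$ along the curve and the trace form thus give a class $c\in H^1(\Bun,\LL_{\Bun/\fM})$. The map $F^*\LL_{\cC'/\fM}\to\omega$ is zero, and its null-homotopy is unique for degree reasons. Hence $\varphi^*c$ has a canonical trivialization.

\begin{lem}\label{lem-fibres}
Let $C$ be a connected nodal curve over an algebraically closed field $k$. Then $\Bun(C)$ is irreducible, $H^0(\Bun(C),\cO)=k$ and $H^0(\Bun(C),\LL)=0$.
\end{lem}

\begin{proof}
Fix an ample $\cO(1)$ and let $V\in\Bun(C)$. For $m\gg0$, the bundle $V(m)$ is globally generated with $H^1=0$, and $N-1$ general sections are everywhere independent. So $V$ is in the image of the vector space
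\[
U=\mathrm{Ext}^1\bigl(\cO((N-1)m),\cO(-m)^{N-1}\bigr).
\]
Any two bundles come from a common $U$, whence the irreducibility. The cokernel of the differential of $U\to\Bun(C)$ at $V$ is $H^1(V(m))^{N-1}=0$, so the map is smooth there. It factors through $[U/\mathbb G_m]$, where $\mathbb G_m$ acts with weight $N$. Invariant functions on $U$ are constant, and invariant $1$-forms vanish.
\end{proof}

\begin{lem}\label{lem-determinant}
We have the following.
\begin{enumerate}
\item The Atiyah class of $\cL$ relative to $\fM$ is $\pm c$.
\item $\varphi^*\cL\simeq\cL'^{\otimes p}$.
\item If $U$ is affine and smooth over $\fM$, then $H^0(\Bun'_U,\LL_{\Bun'/\fM})=0$.
\end{enumerate}
\end{lem}

In (3), the stack $\fM$ is taken over $\ZZ$ although $\Bun'$ has characteristic $p$.

\begin{proof}
Let $U$ be connected, affine and smooth over $\fM$.

(1) Locally on $\Bun_U$, write the cotangent complex as a map $d\colon L^0\to L^1$ of vector bundles. A trivialization of $c_0=\at(\cL)\mp c$ is locally a section $x$ of $L^0$ with $dx=c_0$. By Lemma \ref{lem-fibres}, trivializations are unique.

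One exists on the geometric generic fibre, where the curve is smooth of characteristic zero. This is the Riemann--Roch formula $c_1(\cL)=\pi_*\mathrm{ch}_2(\cV)$ in Hodge cohomology, which identifies bundles with connection with the twisted cotangent bundle of $\cL$; see \cite{BS} and \cite[Appendix]{Tr}. By uniqueness it descends to the generic fibre.

Suppose it has a pole along the irreducible fibre over a codimension one point of $U$. Its leading coefficient is then a non-zero section of $\LL$ on that fibre, contradicting Lemma \ref{lem-fibres}. So it is regular by normality, and it descends to $\fM$ by uniqueness.

(2) For a smooth curve over an algebraically closed field, the Picard functor of the stack of $\mathrm{SL}_N$-bundles is the constant group $\ZZ$, generated by the determinant bundle \cite{Fa,BH}. So $\varphi^*\cL$ is a power of $\cL'$ on the geometric generic fibre. The exponent is $p$, because $c_1(\cL)=-\pi_*c_2(\cV)$ and $F$ has degree $p$.

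Normalize the isomorphism to be the identity at the trivial bundle. It is then unique, and descends to the generic fibre. Its divisor is a sum of vertical divisors, each of which meets the section given by the trivial bundle. So the divisor is zero.

(3) There is a triangle $\cO[1]\to\LL_{\Bun'/\fM}\to\LL_{\Bun'/\fM_{\FF_p}}$, and the last term has no sections by Lemma \ref{lem-fibres}. It suffices to show that $H^1(\Bun'_U,\cO)=0$. A $\mathbb G_a$-torsor is trivial along the section given by the trivial bundle, since $U$ is affine. It is also trivial on each geometric generic fibre, since the Picard functor is constant. Normalize the second trivialization by the first. As in (1), a pole would give a non-zero function on a fibre which vanishes at the trivial bundle. There is none, so the trivialization is regular.
\end{proof}

\subsection{The correlator}

Let $X$ be an admissible family over $R$. Set
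\[
\cM=\Map_{\fM_R}(\cC,X),\qquad\cZ=\Map_{\fM_{R/p}}(\cC',X).
\]
By \eqref{eq-kernel}, the map $i\colon\cZ\to\cM$, $u\mapsto u\circ F$, is a closed immersion onto the inseparable maps. Both stacks are quasi-smooth of relative dimension $2-2g$ over their respective bases.

Choose a vector bundle $V$ of rank $N$ on $X\times_RX$ with $[V]-N[\cO]=[\cO_\Delta]$ in K-theory. This is possible on a projective scheme: the Euler sequence and global generation express the negative of any vector bundle as a vector bundle minus a trivial one. The determinant of $V$ is trivial, since $\Delta$ has codimension $2$.

Pulling back $\cL$ along $\cM\times X\to\Bun$, $(f,x)\mapsto f^*V_x$, defines $D\colon\cM\to\cP$. On geometric points, $D(f)=\det Rf_*\cO_C=\cO(f_*[C])$. In the same way, $\cL'$ defines $D'\colon\cZ\to\cP_{R/p}$.

\begin{defi}
The \emph{correlator} is $\kappa=\chi\circ D\colon\cM\to G$.
\end{defi}

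Let $m\colon\cP_{R/p}\to\cP$ be the $p$-th power map. By Lemma \ref{lem-determinant}\,(2),
\begin{equation}\label{eq-power}
D\circ i\simeq m\circ D',\qquad\text{and therefore}\qquad\kappa\circ i\simeq0.
\end{equation}
The differential $m^*\LL_{\cP/R}\to\LL_{\cP_{R/p}/R}$ is $p$ times the natural map. It thus has a null-homotopy $\eta_0$, given by $p=0$.

The complex $\LL_{G/R}$ is $\cO\cdot[P]\to\cO\cdot dt$, with $[P]\mapsto P'(t)\,dt$. As $P'\equiv0$ modulo $a$, the generator $[P]$ is a section $\xi$ of $\LL_{G/R}[-1]$ over $G_{R/a}$. Let $\nu=\kappa^*\xi$, a section of $\LL_{\cM/\fM_R}[-1]=R\pi_*(f^*\Omega_X\otimes\omega)$ over $\cM_{R/a}$.

\begin{prop}\label{prop-differential}
The map $i^*dD\colon i^*D^*\LL_{\cP/R}\to i^*\LL_{\cM/\fM_R}$ has a null-homotopy $\eta$ with the following properties.
\begin{enumerate}
\item After composing with the map to $\LL_{\cZ/\fM_R}$, it agrees with $D'^*\eta_0$ locally on $\fM$.
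\item On a geometric fibre $X_k$ over $R/\theta$, with non-zero $2$-form $\varpi$, the section $\nu$ is $\iota_{df}\varpi$ up to a unit. The null-homotopy of $i^*\nu$ given by $\eta$ is the one given by $d(u\circ F)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
The differential of a map to $\cP$ is the Atiyah class of the corresponding line bundle. Let $\at_1(V)$ be the Atiyah class along the first factor. The differential of $f\mapsto f^*V_x$ is given by $\at_1(V)$, and the Atiyah class of $f^*V_x$ along the curve is the contraction of $f^*\at_1(V)$ with $df$. By Lemma \ref{lem-determinant}\,(1), $dD$ is therefore
\begin{equation}\label{eq-dD}
\pm\,\iota_{df}f^*\Theta,\qquad\Theta=\mathrm{tr}\bigl(\at_1(V)\otimes\at_1(V)\bigr)\in H^2\bigl(X\times X,\mathrm{pr}_1^*(\Omega_X\otimes\Omega_X)\bigr).
\end{equation}
Let $\eta$ be induced by $d(u\circ F)=0$. It is the pullback of the canonical trivialization of $\varphi^*c$.

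(1) The two null-homotopies are pulled back from two trivializations of the Atiyah class of $\varphi^*\cL\simeq\cL'^{\otimes p}$ in $\LL_{\Bun'/\fM}[1]$. These agree locally on $\fM$ by Lemma \ref{lem-determinant}\,(3).

(2) The section $\chi^*\xi$ of $\LL_{\cP_k}[-1]$ is a function on $\cP_k$ times the trace $H^2(X_k,\cO)\to k$ given by $\varpi$. This function is a unit, since $\cP\to G$ is a local complete intersection. It remains to compute the K\"unneth component of $\Theta$ in $H^0(\Omega\otimes\Omega)\otimes H^2(\cO)$.

The class $\Theta$ is additive in K-theory, so we may replace $V$ by $\cO_\Delta$. It then lifts to $H^2$ with supports in $\Delta$, where it can be computed locally. The Koszul resolution gives $\pm(dx_1\otimes dx_2-dx_2\otimes dx_1)$ times the standard generator of local cohomology. Thus $\pm\Theta$ is the image of the cycle class of $\Delta$ in $H^2(\mathrm{pr}_1^*\Omega^2)$. This class induces the identity in cohomology, so the component we want is $\pm\varpi\otimes\varpi^\vee$. We conclude by \eqref{eq-dD}.
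\end{proof}

\section{Local structure along the inseparable locus}

Let $X$ be an admissible family over $R$, let $\cQ\to X$ be smooth and projective, and let $M$ be a stack of stable maps to $\cQ$. The projection $M\to\cM$ is quasi-smooth. We still write $\kappa$ and $\nu$ for their pullbacks to $M$. Set
\[
Z=M\times_\cM\cZ_{R/\theta},\qquad P_\theta=P/(t-\theta).
\]

\subsection{Equations in a chart}

Let $G_\theta=Z(P,t-\theta)\subset\mathbb A^1_R$ and $Y=M\times_GG_\theta$. The relation $P-P_\theta\cdot(t-\theta)=0$ is a Koszul cycle. It defines a function $w$ of degree $-1$ on $G_\theta$, and hence on $Y$.

The scheme $\Spec R/\theta=Z(t,\theta)$ maps to $G_\theta$. Together with \eqref{eq-power}, this gives a morphism $j\colon Z\to Y$. Since $P_\theta(0)=0$, the restriction of $dw$ to $\Spec R/\theta$ is $\xi$. Therefore $\eta$ gives a null-homotopy $h$ of the section $j^*dw$ of $j^*\LL_{Y/\fM_R}[-1]$.

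Fix a chart $\widetilde M\subset\Spec A$, and let $\widetilde Y$ and $\widetilde Z$ be the pullbacks of $Y$ and $Z$. After completing $A$ along $\widetilde M$, we have $\widetilde M=Z(s_0)$ with $s_0\in\sE_0$. The morphism $\kappa$ is given by $t\in A$ and $\sigma_0\in\sE_0^\vee$ with $\sigma_0(s_0)=P(t)$. Set
\[
\sE=\sE_0\oplus A,\qquad s=(s_0,\,t-\theta),\qquad\sigma=(\sigma_0,\,-P_\theta(t)).
\]
Then $\widetilde Y=Z(s)$, we have $\sigma(s)=0$, and $w$ is the Koszul cycle $\sigma$.

Now complete $A$ further, along the ideal $J$ of $\widetilde Z$. The derived scheme $\widetilde M\times_\cM\cZ$ is quasi-smooth over $R/p$, so it is $Z(\lambda_0,p)$ for some $\lambda_0\in\Lambda_0$. The modules $\Lambda_0$ and $\sE_0$ have the same rank, by equality of the relative dimensions. We have
\[
\widetilde Z=Z(\lambda),\qquad\lambda=(\lambda_0,\theta)\in\Lambda=\Lambda_0\oplus A.
\]
We write $(x,y)$ for the elements of $\Lambda$. The morphism $j$ and the image of $h$ in $\LL_{\widetilde Y/A}[-1]=\sE^\vee$ are given by linear maps
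\[
\phi=(\phi_0,\phi_1)\colon\Lambda\to\sE,\qquad\psi=(\psi_0,\psi_1)\colon\Lambda\to\sE^\vee
\]
with $\phi(\lambda)=s$ and $\psi(\lambda)=\sigma$. They are well defined modulo $J$.

Let $\ell\colon\Lambda\to A$, with $\ell(\lambda)=t$, represent the null-homotopy of $t$ coming from \eqref{eq-power}. The last components are pulled back from $Z(t,\theta)\to G_\theta$, so
\begin{equation}\label{eq-last}
\phi_1=\ell-y,\qquad\psi_1=-(P_\theta/t)\,\ell.
\end{equation}
The component $\psi_0$ is the image of the null-homotopy of $\nu$. By construction, $\phi_0$ and $\ell$ are already defined on $Z(\lambda_0,p)$, and $\psi_0$ on $Z(\lambda_0,a)$. Consequently:
\begin{equation}\label{eq-dependence}
\text{$\phi_0$ and $\ell$ depend on $y$ through $(p/\theta)y$, and $\psi_0$ through $(a/\theta)y$.}
\end{equation}

\subsection{The Lagrangian property}

We give $\sE\oplus\sE^\vee$ the quadratic form $(v,\alpha)\mapsto\alpha(v)$.

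\begin{prop}\label{prop-lagrangian}
Modulo $J$, the map $(\phi,\psi)$ identifies $\Lambda$ with a direct summand of $\sE\oplus\sE^\vee$ of half rank, on which the quadratic form vanishes. Moreover, the common zeros of $s$ and $\sigma$ on $\widetilde M$ are the points of $\widetilde Z$.
\end{prop}

\begin{proof}
\emph{Step 1: isotropy.} A function of degree $-1$ together with a null-homotopy of its differential defines a class in $H^{-1}$ of the fibre of $d\colon\cO\to\LL$. Consider the class defined on $Z$, relative to $\fM_R$, by $j^*w$ and the image of $h$ in $\LL_{Z/\fM_R}$.

The same construction, with $\cP$, $m$ and $\eta_0$ in place of $M$, $i$ and $\eta$, gives a class on $\cP_{R/\theta}$ relative to $R$. By \eqref{eq-power} and Proposition \ref{prop-differential}\,(1), the first class is locally the pullback of the second. But $\cP_{R/\theta}$ is classical and its cotangent complex over $R$ is in degrees $\geqslant-1$. So the fibre of $d$ has no negative cohomology there, and our class vanishes locally.

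Its image relative to $A$ vanishes too. In the Koszul model, the relevant terms of the fibre of $\cO_{\widetilde Z}\to\LL_{\widetilde Z/A}=\Lambda^\vee\otimes\cO_{\widetilde Z}[1]$ are
\[
\textstyle\bigwedge^2\Lambda^\vee\oplus\bigl(\Lambda^\vee\otimes\bigwedge^2\Lambda^\vee\bigr)\longrightarrow\Lambda^\vee\oplus\bigl(\Lambda^\vee\otimes\Lambda^\vee\bigr),
\]
in degrees $-2$ and $-1$. Modulo $J$ the Koszul differentials vanish. The only remaining component is the de Rham differential, which is the inclusion of alternating forms in $\Lambda^\vee\otimes\Lambda^\vee$. Our class is represented by $\sigma\circ\phi$ and the bilinear form $\langle\psi(\cdot),\phi(\cdot)\rangle$. This form is thus alternating modulo $J$, which is the isotropy.

\emph{Step 2: $(\phi_0,\psi_0)$ is injective on $\Lambda_0$ at every geometric point $z$ of $\widetilde Z$.} We work on the geometric fibre over $R/\theta$ containing $z$. The null-homotopy of $\nu$ gives morphisms
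\[
\widetilde Z_k\longrightarrow Z(\nu)\longrightarrow Z(s_0,\sigma_0),
\]
where $Z(\nu)$ is the derived zero locus of $\nu$ on $\widetilde M_k$. The cone of the tangent map of the composite is $(\phi_0,\psi_0)\colon\Lambda_0\to\sE_0\oplus\sE_0^\vee$, placed in degrees $0$ and $1$. It suffices to show that for each of the two morphisms, this cone is in degrees $\geqslant1$ at $z$.

Let $u\colon C'\to X_k$ be the map underlying $z$, and let $W=u^*T_{X_k}$. The linearization of $f\mapsto df$ at $u\circ F$ is the canonical connection on $F^*W$. By Proposition \ref{prop-differential}\,(2) and the non-degeneracy of $\varpi$, the first cone is the cone of
\[
R\Gamma(C',W)\longrightarrow R\Gamma\bigl(C',W\otimes[F_*\cO_C\xrightarrow{d}F_*\omega]\bigr).
\]
By \eqref{eq-kernel} it is $R\Gamma(C',W\otimes\operatorname{coker}d)[-1]$, which is in degrees $\geqslant1$.

The section $\sigma_0$ is the image of $\nu$ under $\LL_{\cM/\fM}[-1]\to\LL_{\widetilde M/A}[-1]=\sE_0^\vee$, and the second cone is the fibre of this map. It is an extension of $\LL_{A/\fM}[-1]$ by $\LL_{\widetilde M/\cM}[-2]$. Both are in degrees $\geqslant1$, since $A$ is smooth over $\fM_R$ and $\widetilde M\to\cM$ is quasi-smooth.

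\emph{Step 3: injectivity on $\Lambda$.} Let $(x,y)$ be in the kernel of $(\phi,\psi)$ at $z$. If $p=2$, then $P_\theta=t$, and \eqref{eq-last} gives $\phi_1+\psi_1=-y$. So $y=0$, and $x=0$ by Step 2. If $p$ is odd, then $a/\theta$ and $p/\theta$ vanish at $z$. So $x=0$ by \eqref{eq-dependence} and Step 2, and then $\phi_1=-y$ gives $y=0$.

\emph{Step 4: the common zeros.} At a common zero of $s$ and $\sigma$ we have $t=\theta$ and $P_\theta(\theta)=(p-1)a=0$, so $\theta=0$. The fibre considered at the end of Step 2 has no $H^0$ at any point of $\widetilde M_k$. Thus $\sigma_0=0$ implies $\nu=0$, that is $df=0$. The converse follows from $(s,\sigma)=(\phi,\psi)(\lambda)$.
\end{proof}

Over $A/J$, choose an isotropic complement of $\Lambda$. The Clifford algebra of $\sE\oplus\sE^\vee$ is then the endomorphism algebra of both $\bigwedge^\bullet\sE^\vee$ and $\bigwedge^\bullet\Lambda^\vee$. So there is an isomorphism of $\ZZ/2$-graded Clifford modules
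\begin{equation}\label{eq-clifford}
\textstyle\bigwedge^\bullet\sE^\vee\simeq\bigwedge^\bullet\Lambda^\vee\otimes\mathcal N[\epsilon]\qquad\text{over }A/J,
\end{equation}
where $\Lambda$ acts on the right-hand side by contraction, $\mathcal N$ is a line bundle and $\epsilon\in\ZZ/2$ is locally constant.

At a point $z$, the spinor killed by $\Lambda$ has the parity of $\dim(\Lambda\cap\sE^\vee)$. So $\epsilon(z)=\dim\ker\phi_z$ modulo $2$, and this dimension is that of $H^{-1}(\LL_{Z/Y}|_z)$. Hence $\epsilon$ is compatible with base change of admissible families. It only depends on the map $u\colon C'\to X_k$, and not on the chart, the markings or $\cQ$.

\subsection{The parity}\label{sec-parity}

Let $B=F_*\cO_C/\cO_{C'}$.

\begin{lem}\label{lem-even}
Let $X_k$ be a smooth surface over an algebraically closed field of characteristic $2$, with a nowhere vanishing, locally exact $2$-form $\varpi$. For any map $u\colon C'\to X_k$ from a smooth connected projective curve, $h^0(C',u^*T_{X_k}\otimes B)$ is even.
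\end{lem}

\begin{proof}
Let $W=u^*T_{X_k}$. The claim is clear if $u$ is constant, so assume it is not. The sheaf $B$ is a theta characteristic. It is locally generated by $dx$, whose square is $dx'$, where $x'=x^2$ is a coordinate on $C'$. So the square of a Laurent section of $B$ has no residue.

A local primitive $\alpha=\sum\alpha_jdx_j$ of $\varpi$ defines a quadratic form on vector fields,
\[
q_\alpha(v)=v(\alpha(v))-\alpha(v\circ v)=\sum\partial_i\alpha_j\,v_iv_j,
\]
with polarization $\varpi$. By Cartier's formula, changing $\alpha$ by a closed form changes $q_\alpha$ by the square of a $1$-form. We obtain quadratic forms on $W\otimes B$ with values in $\omega_{C'}$, whose residues do not depend on $\alpha$. This remains true if $\alpha$ is only defined near the generic point of $u(C')$. The sum of the residues is a quadratic form $q$ on the adeles of $W\otimes B$. It vanishes on integral adeles, and on rational sections by the residue theorem.

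Write $u$ as an iterated Frobenius followed by a map $u_1\colon C_1\to X_k$ with $du_1\neq0$. Let $L_1\subset u_1^*T_{X_k}$ be the saturation of $T_{C_1}$, and let $L\subset W$ be its pullback. Let $x$ be a local coordinate on $C_1$ and $v=du_1(\partial_x)$. In characteristic $2$, the derivative of any function on a curve is a square. This has two consequences.
\begin{itemize}
\item The components of $v$ are squares, so $v$ vanishes to even order, and $\deg L$ is even.
\item The function $q_\alpha(v)=\partial_x(\alpha(v))$ is a square, so $q$ vanishes on the adeles of $L\otimes B$.
\end{itemize}

We have $W/L\simeq L^{-1}$. Consider the connecting map
\[
\partial\colon H^0(L^{-1}\otimes B)\longrightarrow H^1(L\otimes B)=H^0(L^{-1}\otimes B)^\vee.
\]
Given a section $b$, choose a rational lift $r$ and an integral adelic lift $o$ to $W\otimes B$. Then $r-o$ is an adele of $L\otimes B$ representing $\partial b$, and
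\[
\langle\partial b,b\rangle=\sum\operatorname{Res}\varpi(r,o)=q(r-o)+q(r)+q(o)=0.
\]
So $\partial$ is alternating and has even rank. Modulo $2$, we get
\[
h^0(W\otimes B)\equiv h^0(L\otimes B)+h^0(L^{-1}\otimes B)\equiv\chi(L\otimes B)=\deg L\equiv0.\qedhere
\]
\end{proof}

\begin{prop}\label{prop-parity}
For the models of Proposition \ref{prop-models}, we have $\epsilon=0$.
\end{prop}

\begin{proof}
First let $z$ lie over a point where $G\simeq\alpha_p$. Then $p/\theta$ vanishes at $z$. By \eqref{eq-last} and \eqref{eq-dependence}, $\ker\phi_z$ is isomorphic to the kernel of $\phi_0$ on $\Lambda_0$. This is $H^0$ of the cone of $R\Gamma(C',W)\to R\Gamma(C,F^*W)$, namely $H^0(C',W\otimes B)$. The sheaf $B$ is the pushforward of the corresponding sheaf on the normalization, so we may assume that $C$ is smooth and connected.

If $p=3$, then $W$ is trivial of rank $2$, and the dimension is even. If $p=2$, it suffices by Lemma \ref{lem-even} to check that the Cartier operator kills $\varpi$. Otherwise $X_k$ would be Frobenius split, and Frobenius would be injective on $H^1(X_k,\cO)$. The formal group of $\Pic^\tau(X_k)$ would then be of multiplicative type, contradicting the existence of a quotient $\alpha_2$.

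This settles the bielliptic case. In the Enriques case, we use the family over $R_0$. After adding markings we may take $\cQ=X$, so that $Z$ is defined and proper over $R_0/\theta$. Each connected component of $Z$ meets the closed fibre, where $\epsilon=0$. As $\epsilon$ is locally constant, it vanishes everywhere.
\end{proof}

\section{Comparison of the correlated classes}

Let $X$ be a model over $R$, with fraction field $K$ and normalized valuation $\mathrm{val}$. Let $\cQ\to X$ and $M$ be as in the previous section. The correlator splits the generic fibre:
\[
M_K=\bigsqcup_{\vartheta\in G(R)}M^\vartheta.
\]
Let $X'$ be the $k$-surface whose Frobenius twist is $X_k$, let $F_X\colon X'\to X_k$ be the relative Frobenius, and set $Q'=\cQ_k\times_{X_k}X'$. Let $M'$ be the stack of stable maps to $Q'$ whose composite with $Q'\to\cQ_k$ lies in $M_k$. Composition gives a finite morphism $\Phi\colon M'\to M_k$.

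\begin{theo}\label{theo-frobenius}
For every non-zero $\theta\in G(R)$, we have in $A_\bullet(M_k)$
\[
\spe[M^0]^\vir-\spe[M^\theta]^\vir=p^{2g-2}\,\Phi_*[M']^\vir.
\]
\end{theo}

Any non-zero point of $G(R)$ may play the role of $\theta$ in the previous sections. We fix a chart on which the pullback is injective in the virtual dimension. For a quasi-smooth derived scheme, $\cO^\vir$ denotes the class in $G_0$ of the alternating sum of the homology sheaves of its structure sheaf.

Over the completion of $A$ along $\widetilde M$, consider the $\ZZ/2$-graded complex
\[
\KK=\bigl(\textstyle\bigwedge^\bullet\sE^\vee,\ \iota_s+\sigma\wedge\bigr).
\]
Its homology is killed by the components of $s$ and $\sigma$. By Proposition \ref{prop-lagrangian} it is supported on $\widetilde Z_k$, so it has an Euler characteristic $[\KK]\in G_0(\widetilde M_k)$. We compute it in two ways.

\begin{lem}\label{lem-global}
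We have $[\KK]=\mathrm{val}(\theta)\bigl(\spe\cO^\vir_{\widetilde M_K}-p\,\spe\cO^\vir_{\widetilde M^\theta}\bigr)$.
\end{lem}

\begin{proof}
A coherent sheaf $\cF$ on the classical truncation of $\widetilde M$ is killed by $P=(t-\theta)P_\theta$. We may therefore set
\[
\mathsf h(\cF)=[\ker P_\theta/\im(t-\theta)]-[\ker(t-\theta)/\im P_\theta].
\]
The two factors are coprime over $K$, so this lies in $G_0(\widetilde M_k)$. It is additive in $\cF$.

The differential of $\KK$ has three parts, of degrees $-1$, $0$ and $1$ for the exterior degree in $\sE_0^\vee$. They are $\iota_{s_0}$, the periodic differential $(t-\theta,-P_\theta)$, and $\sigma_0\wedge$. The associated finite spectral sequence starts with the homology of $\iota_{s_0}$, followed by the periodic differential. Hence $[\KK]=\mathsf h(\cO^\vir_{\widetilde M})$.

It remains to show that
\[
\mathsf h(\cF)=\mathrm{val}(\theta)\bigl(\spe[\cF_K]-p\,\spe[\cF|_{\widetilde M^\theta}]\bigr).
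\]
Both sides are additive, and vanish for sheaves supported on the special fibre. We may thus assume that $\cF$ is flat over $R$ and that $t$ acts by a root $\vartheta$ of $P$. If $\vartheta\neq\theta$, then $\mathsf h(\cF)=[\cF/(\vartheta-\theta)]$, and $\vartheta-\theta$ has valuation $\mathrm{val}(\theta)$. If $\vartheta=\theta$, then $\mathsf h(\cF)=-[\cF/P_\theta(\theta)]$, and $P_\theta(\theta)$ has valuation $(p-1)\mathrm{val}(\theta)$. The formula holds in both cases.
\end{proof}

\begin{lem}\label{lem-local}
We have $[\KK]=\mathrm{val}(\theta)\,i_*\bigl(\mathcal N\otimes\cO^\vir_{\widetilde Z_k}\bigr)$.
\end{lem}

\begin{proof}
We may complete $A$ along $J$. By Proposition \ref{prop-lagrangian}, $(\phi,\psi)$ is a split injection, so the components of $s$ and $\sigma$ generate $J$. The sections $s/\hbar$ and $\sigma/\hbar$ define a periodic complex over the extended Rees algebra $A[\hbar,J/\hbar]$, whose homology is a finite $(A/J)[\hbar]$-module. Its derived restrictions to $\hbar=1$ and $\hbar=0$ therefore have the same class in $G_0(A/J)$.

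The first restriction is $\KK$. The second is $\bigwedge^\bullet\sE^\vee\otimes\mathrm{gr}_JA$, with differential the Clifford multiplication by $(\phi,\psi)(\bar\lambda)$, where $\bar\lambda$ is the initial form of $\lambda$. By \eqref{eq-clifford} and Proposition \ref{prop-parity}, it is the Koszul complex of $\bar\lambda$ over $\mathrm{gr}_JA$, tensored with $\mathcal N$.

The same deformation, applied to $\lambda/\hbar$, identifies the class of this Koszul complex with $\cO^\vir_{\widetilde Z}$. Finally, filtering $R/\theta$ by copies of $k$ gives $\cO^\vir_{\widetilde Z}=\mathrm{val}(\theta)\,\cO^\vir_{\widetilde Z_k}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-frobenius}]
We apply the Riemann--Roch map $G_0\to A_\bullet$ to the two lemmas. It commutes with proper pushforward and with specialization \cite[Chapters 18 and 20]{Fu}. It sends $\cO^\vir$ to the virtual class capped with the virtual Todd class \cite{FG,Kh}. The component of the virtual dimension gives, on the chart and hence on $M_k$,
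\[
\spe[M_K]^\vir-p\,\spe[M^\theta]^\vir=i_*[Z_k]^\vir.
\]
In particular $\spe[M^\theta]^\vir$ does not depend on $\theta\neq0$. The left-hand side is therefore $\spe[M^0]^\vir-\spe[M^\theta]^\vir$.

It remains to compare $Z_k$ and $M'$. Let $H=\Spec A_k$, taken before completion, and let $\cM'_H=\Map_H(\cC,X')$. Then $\cZ_H=\Map_H(\cC',X_k)$ is the Frobenius twist of $\cM'_H$ relative to $H$. Composition with $F_X$ is $i\circ\rho$, where $\rho\colon\cM'_H\to\cZ_H$ is the relative Frobenius. We claim that
\begin{equation}\label{eq-rho}
\rho_*[\cM'_H]^\vir=p^{2-2g}[\cZ_H]^\vir.
\end{equation}
The Frobenius of $\cM'_H$ over $k$ multiplies cycles of dimension $d$ by $p^d$, and here $d=\dim H+2-2g$. It is the composite of $\rho$ with a base change of the Frobenius of $H$. The latter is a flat universal homeomorphism of degree $p^{\dim H}$. It pulls back the virtual class to the virtual class, and its pushforward is injective on rational Chow groups. This proves \eqref{eq-rho}.

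The pullback of $M'$ to the chart is the base change of $\rho$ along the quasi-smooth morphism $\widetilde Z_k\to\cZ_H$. Virtual pullback commutes with proper pushforward \cite{Ma}. So \eqref{eq-rho} gives $\Phi_*[M']^\vir=p^{2-2g}\,i_*[Z_k]^\vir$.
\end{proof}

\section{The multiple cover formulas}

Each of the five families is connected and the statements are deformation invariant. We may therefore take $S$ to be the geometric generic fibre of a model $X$, after choosing $\overline K\simeq\CC$. We use $\ell$-adic cohomology with $\ell\neq p$, and identify the cohomology of the two fibres of $X$ and of $\overline M_{g,n}$ by specialization.

The inverse of the Frobenius of $W(k)$ extends to an automorphism of $\overline K$. Conjugating $X$ by it shows that $X'$ is the reduction of a complex surface $S'$ of the same family as $S$.

\subsection{Surfaces}

\begin{lem}\label{lem-twist}
The sum of the classes $\overline\Omega^{X'}_{g,b'}(F_X^*\gamma)$ over the $b'$ such that $F_{X*}b'=b$ is $p^{\sum\deg\gamma_i}\,\overline\Omega_{g,b/p}(\gamma)$.
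\end{lem}

\begin{proof}
Choose $\sqrt p\in\overline\QQ_\ell$. Then $\Psi=p^{-\deg}F_X^*$ is a graded ring isomorphism $H^\bullet(S)\to H^\bullet(S')$. It preserves the class of a point, the lattice $\Num$ and the positive cone. On curve classes $F_{X*}=p\Psi^{-1}$. By deformation invariance the classes $\overline\Omega$ of $X'$ are those of $S'$. It thus suffices to show that $\Psi$ preserves the classes $\overline\Omega$.

For Enriques surfaces, the monodromy group is the group of all isometries of $\Num$ preserving the positive cone; see \cite[Section 3]{Ob}. So $\Psi$ is a parallel transport.

For bielliptic surfaces, $\Num$ is a hyperbolic plane, and one of its two isotropic lines is $\bigwedge^2H^1$. So $\Psi$ agrees on even cohomology with any parallel transport, and differs from it by an element of $\mathrm{SL}(H^1)$. Deforming $E_1$ gives monodromy which is Zariski dense in $\mathrm{SL}(H^1)$ and trivial on even cohomology. Hence this group preserves the classes $\overline\Omega$.
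\end{proof}

The element $-1\in\mathrm{SL}(H^1)$ also shows that $\overline\Omega_{g,b}(\gamma)=0$ when $e$ is not an integer.

\begin{theo}\label{theo-surfaces}
Formula \eqref{eq-main} holds for all $g$, $n$, $\beta$ and $\gamma$.
\end{theo}

\begin{proof}
Fix $b$, and consider the following function on the $T$-torsor of lifts of $b$:
\[
\Pi(\beta)=\Omega_{g,\beta}(\gamma)-\delta_\beta\,p^e\,\overline\Omega_{g,b/p}(\gamma).
\]
If $p$ divides $b$, exactly one lift has $\delta_\beta=1$, because $pT=0$. Every homomorphism to $\ZZ/p$ kills this lift.

Given a non-zero homomorphism $T\to\ZZ/p$, let $\chi\colon H_2(S,\ZZ)\to G(R)=\ZZ/p$ be its extension provided by Proposition \ref{prop-models}. Apply Theorem \ref{theo-frobenius} with $\cQ=X$ and push forward to $\overline M_{g,n}\times X_k^n$. The morphism $\Phi$ preserves the source curve, and composes the evaluation maps with $F_X$. By Lemma \ref{lem-twist}, for every $\theta\neq0$,
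\[
\sum_{\chi(\beta)=0}\Omega_{g,\beta}(\gamma)-\sum_{\chi(\beta)=\theta}\Omega_{g,\beta}(\gamma)=p^{e}\,\overline\Omega_{g,b/p}(\gamma).
\]
So $\Pi$ has the same sum over all the level sets of $\chi$. Its Fourier coefficients at the non-trivial characters of $T$ therefore vanish, and $\Pi$ is constant. Averaging over the lifts of $b$ gives \eqref{eq-main}.
\end{proof}

For an Enriques surface, set $N_{g,\beta}=\int_{[\overline M_g(S,\beta)]^\vir}(-1)^{g-1}\lambda_{g-1}$, and define $\omega_g(n)$ by
\[
\sum_{g,n}(-1)^{g-1}\omega_g(n)z^{2g-2}\mathsf q^n=\prod_{m\geqslant1}\frac{(1-e^z\mathsf q^{2m})^2(1-e^{-z}\mathsf q^{2m})^2(1-\mathsf q^{2m})^4}{(1-e^z\mathsf q^{m})^2(1-e^{-z}\mathsf q^{m})^2(1-\mathsf q^{m})^{12}}.
\]
The Klemm--Mari\~no formula \cite[Theorem 1.1]{Ob} states that, for a non-zero effective $b$,
\[
N_{g,\beta}+N_{g,\beta+K_S}=2\sum_{r|b,\ r\text{ odd}}r^{2g-3}\,\omega_g\Bigl(\frac{b^2}{2r^2}\Bigr).
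\]

\begin{coro}\label{coro-KM}
For $g\geqslant1$ and every lift $\beta$ of a non-zero effective $b$,
\[
N_{g,\beta}=\sum_{\substack{r|b\\ r\text{ odd}}}r^{2g-3}\,\omega_g\Bigl(\frac{b^2}{2r^2}\Bigr)\ \pm\ 2\!\!\sum_{\substack{r|b\\ r\equiv2\bmod4}}\!\!r^{2g-3}\,\omega_g\Bigl(\frac{b^2}{2r^2}\Bigr),
\]
where the sign is $+$ if and only if $\beta\in2H_2(S,\ZZ)$.
\end{coro}

\begin{proof}
Integrate \eqref{eq-main} against $(-1)^{g-1}\lambda_{g-1}$, with $n=0$ and $e=2g-2$, and insert the Klemm--Mari\~no formula. For $g=1$, use one divisor insertion and the divisor equation.
\end{proof}

\begin{expl}
Let $f$ be a half-fibre of an elliptic pencil on a general Enriques surface. The corollary gives $N_{1,2f}=2$ and $N_{1,2f+K_S}=0$. The second value can be seen directly. The only divisor in $|2f+K_S|$ is the disjoint union of the two half-fibres, and it is not the image of a connected curve.
\end{expl}

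\subsection{The Enriques Calabi--Yau threefold}

\begin{theo}\label{theo-threefold}
For all $g$, $\beta$ and $d$, we have
\[
N_{g,2\beta,d}-N_{g,2\beta+K_S,d}=2^{2g-2}\bigl(N_{g,\beta,d}+N_{g,\beta+K_S,d}\bigr).
\]
If $\beta$ is not divisible by $2$ in $\Num(S)$, then $N_{g,\beta,d}=N_{g,\beta+K_S,d}$.
\end{theo}

\begin{proof}
The Enriques model has $\Pic^\tau\simeq\mu_2$, so the K3 cover extends to an \'etale double cover $\widetilde X\to X$. Let $E$ be an elliptic curve over $R$, and set $\cQ=(\widetilde X\times E)/(\ZZ/2)$. It is smooth and projective over $X$, and finite over $X\times\mathbb P^1$. We apply Theorem \ref{theo-frobenius} to the unmarked stable maps of class $b\in\Num$ over $X$ and of degree $d$ over $\mathbb P^1$.

The threefold $Q'$ is obtained by the same construction from $X'$ and $E_k$. It is therefore the reduction of the Enriques threefold of $S'$. The map $Q'\to\cQ_k$ commutes with the projections to $\mathbb P^1$. So $M'$ is empty if $b$ is not divisible by $2$, and otherwise parametrizes the maps of class $(\Psi(b/2),d)$. As $\Psi$ is a parallel transport, the degree of $[M']^\vir$ is the sum of the $N_{g,\beta,d}$ over the two lifts $\beta$ of $b/2$. The component $M^0$ is the one of class $2\beta$. Taking degrees in Theorem \ref{theo-frobenius} gives both statements.
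\end{proof}

\end{document}
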